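\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\CC{\mathbb C}\def\HH{\mathbb H}\def\TT{\mathbb T}\def\Gm{\mathbb G_m}
\def\Cscr{\mathcal C}\def\Fscr{\mathcal F}\def\Gscr{\mathcal G}\def\Hscr{\mathcal H}\def\Kscr{\mathcal K}
\def\Mscr{\mathcal M}\def\Nscr{\mathcal N}\def\Oscr{\mathcal O}\def\Pscr{\mathcal P}\def\Sscr{\mathcal S}\def\Tscr{\mathcal T}
\def\coh{\operatorname{coh}}\def\Perf{\operatorname{Perf}}\def\Hom{\operatorname{Hom}}\def\RHom{\operatorname{RHom}}
\def\sHom{R\mathcal Hom}\def\SSup{\operatorname{SS}}\def\ssup{\operatorname{ss}}\def\Sp{\operatorname{Sp}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\id{\operatorname{id}}\def\pr{\operatorname{pr}}\def\val{\operatorname{val}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
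\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\title{HMS symmetries of degenerating abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $X$ be a regular Mumford model, with monomial periods, of a totally degenerate abelian variety $A$ of any dimension. The mirror of $X$ is a complex abelian variety with a smooth ample divisor. Let $\Kscr$ be the moduli stack of such mirrors with a volume form, the ``stringy K\"ahler moduli space'' of $X$. We show that $\pi_1(\Kscr)$ acts on the derived category of the total space $X$, and hence on that of its boundary divisor. The induced action on $A\times\hat A$ is the Gauss--Manin monodromy, and it realizes the whole symplectic group of Orlov and Polishchuk. For arbitrary periods we deduce that every derived equivalence between generic fibers extends, up to a translation, to the Mumford models.
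\end{abstract}
\maketitle

\section{Introduction}
Let $R$ be a complete discrete valuation ring with uniformizer $\varpi$ and fraction field $K$. Let $N$ be a lattice of rank $g$, let $Y\subset N$ have finite index, and let $\Sigma$ be a regular unimodular $Y$-periodic triangulation of $N_\RR$. The cone over $\Sigma$ is the fan of a toric Calabi--Yau variety of infinite type. Mumford's construction \cite{Mu} turns it into a regular projective $R$-scheme $X$ with trivial relative canonical sheaf. The generic fiber of $X$ is the abelian variety $A=(N\otimes\Gm)/\varpi^Y$, and the special fiber $\partial X$ is the toric boundary modulo $Y$.

The Hori--Vafa recipe attaches to a fan a linear combination of the monomials given by its rays. In our case this is a theta function. So the mirror of $X$ is a pair $(B,\Theta)$, where $B$ is a torsor under a complex abelian variety and $\Theta$ is a smooth ample divisor whose type is given by the elementary divisors of $N/Y$. See \cite{AAK,KL,Ca,Th} for mirror symmetry in this setting. Accordingly we take as the \emph{stringy K\"ahler moduli space (SKMS)} of $X$ the moduli stack
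\[
\Kscr=\{(B,\Theta,\mathrm{vol})\},
\]
where $\mathrm{vol}$ is a holomorphic volume form on $B$, which accounts for gradings.

Homological mirror symmetry (HMS) predicts that the fundamental group of the SKMS of a Calabi--Yau variety acts on its derived category. For crepant resolutions of affine toric varieties this was proved by Halpern-Leistner and Sam in the quasi-symmetric case \cite{HLS}; see \cite{BHH} for surfaces and a survey. \v Spenko and Van den Bergh \cite{SVdB} treat arbitrary polytopes, and obtain the action for the toric boundary divisor. They point out that for the total space the available A-models depend on choices which get in the way of parallel transport. In the periodic setting we construct an A-model without such choices, and we obtain the action on the total space.

\begin{theorem}[Theorem \ref{th:main}]\label{th:1}
The group $\pi_1(\Kscr)$ acts on $D^b(\coh(X))$ by $R$-linear autoequivalences. Hence it also acts on $\Perf(\partial X)$ and on $D^b(\coh(\partial X))$.
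\end{theorem}

For $g=1$, $\pi_1(\Kscr)$ is a graded mapping class group of a punctured torus, and such actions are known; see \cite{Si,LP}. We know of no earlier construction for $g\ge2$.

\begin{example}
Let $g=2$ and $Y=N$. Then $X$ is the local model of Bryan's banana threefold \cite{Br} along a singular fiber, and $\Kscr$ is a $\CC^*$-bundle over $\Mscr_2$. So a central extension of the genus two mapping class group acts on $D^b(\coh(X))$.
\end{example}

Unlike the SKMS of an affine toric variety, $\Kscr$ contains loops which exchange the base and the fibers of the SYZ fibration of $B$. To describe their effect, recall from \cite{Or,Po} that an equivalence $D^b(\coh(A))\cong D^b(\coh(A'))$ induces an \emph{isometric} isomorphism $A\times\hat A\cong A'\times\hat A'$. The variety $A\times\hat A$ is uniformized by a torus, whose character lattice $\Gamma$ is identified with $H_1(B,\ZZ)$.

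\begin{theorem}[Theorem \ref{th:generic}, Proposition \ref{prop:line}]\label{th:2}
\leavevmode
\begin{enumerate}
\item The action of $\pi_1(\Kscr)$ on $A\times\hat A$ induced by Theorem \ref{th:1} is given by the Gauss--Manin monodromy on $H_1(B,\ZZ)$. Every isometric automorphism of $A\times\hat A$ occurs.
\item The loops which rotate the coefficients of the theta function near the cusp belonging to $\Sigma$ act by tensoring with the line bundles $\Oscr_X(D)$, for divisors $D$ supported on $\partial X$.
\end{enumerate}
\end{theorem}

The construction does not depend on the periods of $A$ until its last step. Connecting different cusps of $\Kscr$ therefore gives the following.

\begin{theorem}[Theorem \ref{th:extend}]\label{th:3}
Let $X$, $X'$ be Mumford models (\S\ref{sec:mumford}) with arbitrary periods and with generic fibers $A$, $A'$. Every $K$-linear equivalence $D^b(\coh(A))\cong D^b(\coh(A'))$ extends, after composition with a translation, to an $R$-linear equivalence $D^b(\coh(X))\cong D^b(\coh(X'))$.
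\end{theorem}

Earlier results on extending Fourier--Mukai transforms over singular fibers include those for threefolds \cite{BM}, for compactified Jacobians \cite{Ar} and for torus rank one \cite[Theorem 1.5]{BMP}.

Let us outline the proof. The universal cover of the circle bundle of $\Oscr_B(\Theta)$ is an open subset of the cosphere bundle of $\RR^{g+1}$. We take the sheaves on $\RR^{g+1}$ whose singular support lies where the theta function is nearly real and positive, and we divide by those which are killed by half a turn of the circle. The resulting category is locally constant in $(B,\Theta)$ (\S\ref{sec:families}). Near a cusp an explicit rounding operator moves every sheaf onto the periodic FLTZ skeleton (\S\ref{sec:tropical}). Finally we divide by the deck group (\S\ref{sec:descent}).

Several ideas are borrowed. The use of the extra variable is due to Tamarkin \cite{Ta}; see \cite{KPS} for prequantization bundles. That a gap in the lengths of Reeb chords makes sheaf categories invariant under deformation is an idea of Zhou \cite{Zh1} and of Nadler and Shende \cite{NS}. The flow in \S\ref{sec:families} comes from the theory of open books \cite{Gi}. Adapting the K\"ahler potential to the triangulation is an idea of Zhou \cite{Zh2}, also used in \cite{SVdB}. Here rounding takes the place of the tailoring and the computation of skeleta in \cite{GS,Zh2,SVdB}.

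\subsection*{Comment on assumptions}
There is no restriction on the characteristic of $K$ or of the residue field. As in \cite{SVdB}, an action means an action on an object of the homotopy category of dg categories. We use no Floer theory, and we do not compare our A-model with a Fukaya category. We do not determine the kernel of the action, and we do not treat affine toric varieties.

\section{$\Sigma$-notions}
\subsection{Mumford models}\label{sec:mumford}
Put $M=\Hom(N,\ZZ)$. We fix a unimodular $Y$-invariant triangulation $\Sigma$ of $N_\RR$ with vertex set $N$. We assume it is \emph{regular}: there is a function $\nu=\frac12Q+(\text{a $Y$-periodic function})$ on $N$, with $Q$ a positive definite quadratic form, whose piecewise linear extension is convex and has the maximal simplices as its domains of linearity. We identify a simplex with its set of vertices, and we count $\emptyset$ as a simplex.

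Let $\tilde X$ be the smooth toric scheme over $\ZZ$ whose fan is the cone over $\Sigma\times\{1\}$. Its torus $\TT$ has character lattice $M\oplus\ZZ$. We write $U_\sigma$ for its affine charts and $D_a$ ($a\in N$) for its toric divisors, and we put $t=\chi^{(0,1)}$. Let $\tilde X_R$ be the base change along $\ZZ[t]\to R$, $t\mapsto\varpi$.

A \emph{period pairing} is a bimultiplicative map $q:Y\times M\to K^*$ with $\val q(y,m)=\langle m,y\rangle$. It embeds $Y$ in $N\otimes K^*$, and the translation action of $Y$ extends to $\tilde X_R$. A \emph{Mumford model} is a projective $R$-scheme $X$ whose $\varpi$-adic completion is the quotient by $Y$ of the completion of $\tilde X_R$. It is regular. The periods are \emph{monomial} if $q(y,m)=\varpi^{\langle m,y\rangle}$, and in that case $X$ exists for every $\Sigma$ \cite{Mu}, \cite[Ch.~III]{FC}.

\subsection{Heisenberg groups}\label{sec:heis}
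Put $W=M_\RR\times\RR$, with points $z=(x,s)$. For $p\in N_\RR$ put $\ell_p(z)=s+\langle x,p\rangle$. Via $(z,p)\mapsto(z,d\ell_p)$ we view $J=W\times N_\RR$ as an open subset of the cosphere bundle $S^*W$. It has the contact form $\alpha=ds+p\,dx$.

Let $\HH$ be the group of the affine maps
\[
h_{m,y,c}:W\to W:(x,s)\mapsto(x+m,\ s+c-\langle x,y\rangle)
\]
with $m\in M_\RR$, $y\in N_\RR$, $c\in\RR$. Its center consists of the $T_c:=h_{0,0,c}$. It acts simply transitively on $J$ (with $p\mapsto p+y$) and preserves $\alpha$. Let $H\subset\HH$ be the cocompact lattice given by $m\in M$, $y\in Y$, $c\in\ZZ$. It is a central extension of $\Gamma:=M\oplus Y$ by $\ZZ$.

Put $V=M_\RR\times N_\RR$, with the symplectic form $d\alpha$. Let $\Gscr\cong\HH\rtimes\Sp(V)$ be the group of diffeomorphisms of $J$ which preserve $\alpha$ and cover affine maps of $V$. Let $\tilde\Gscr\supset\HH$ be its universal cover, and let $\Nscr\subset\Gscr$, $\tilde\Nscr\subset\tilde\Gscr$ be the normalizers of $H$.

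Given $q$, let $\hat H$ be the group of the operators
\[
K[M]\to K[M]:\chi^{-x}\mapsto k\,q(y,x)\chi^{-x-m}\qquad(k\in K^*,\ m\in M,\ y\in Y).
\]
It is a central extension of $\Gamma$ by $K^*$ with commutator
\[
e((m,y),(m',y'))=q(y,m')/q(y',m).
\]
Sending the above operator to $h_{m,y,-\val k}$ identifies $\hat H/R^*$ with $H$. For monomial periods, the operators with $k\in\varpi^\ZZ$ give a splitting $\hat H=H\times R^*$.

\begin{lemma}\label{lem:lift}
Let $(Y',q')$ be a second choice of $(Y,q)$. An isomorphism $\Gamma\to\Gamma'$ carrying $e$ to $e'$ lifts to an isomorphism $\hat H\to\hat H'$ which is the identity on $K^*$. The induced isomorphism $H\to H'$ is conjugation by an element of $\Gscr$.
\end{lemma}
\begin{proof}
Central extensions of a free abelian group are classified by their commutators. By Malcev's theorem $H\to H'$ extends to an automorphism of $\HH$ fixing the center. Such automorphisms form the group $V\rtimes\Sp(V)$, so they come from $\Gscr$.
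\end{proof}

\subsection{The SKMS}\label{sec:skms}
By a \emph{section} we mean a smooth $H$-invariant function $f:J\to\CC$ with $f\circ T_c=e^{2\pi ic}f$. This is the same as a section of the Hermitian line bundle with connection on $V/\Gamma$ defined by $(H\backslash J,\alpha)$.

Let $\Tscr$ be the space of pairs $(I,f)$, where $I$ is a complex structure on $V$ compatible with $d\alpha$ and $f$ is an $I$-holomorphic section with smooth divisor. It is the complement of an analytic subset in the vector bundle of theta functions over the Siegel space. It is non-empty by \S\ref{sec:cusp}, and hence connected. We usually write $f$ for $(I,f)$.

\begin{lemma}\label{lem:pi1}
An element of $\pi_1(\Kscr,f)$ is a pair consisting of $\gamma\in\tilde\Nscr/H$ and a path from $\gamma f$ to $f$ in $\Tscr$, up to homotopy of such pairs. Its monodromy on $H_1(V/\Gamma,\ZZ)=\Gamma$ is induced by $\gamma$.
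\end{lemma}
\begin{proof}
For a pair $(B,\Theta)$, the bundle $\Oscr_B(\Theta)$ has a Hermitian metric with translation invariant curvature, which is unique up to scale. The identifications of its circle bundle and connection with $(H\backslash J,\alpha)$, covering affine maps, form a torsor under $\Nscr/H$. So the stack of pairs is $[\Tscr/(\RR_{>0}\times\Nscr/H)]$.

The space of pairs $(I,\mathrm{vol})$ is $\RR_{>0}\times\Sp(V)/SU(g)$. Its fundamental group is $\pi_1(\Sp(V))$, and its universal cover has contractible fibers over the Siegel space. Hence $\Kscr$ is homotopy equivalent to $[\Tscr/(\tilde\Nscr/H)]$, and the lemma follows.
\end{proof}

\section{Some microlocal sheaf theory}
\subsection{Conventions}
Categories are $\ZZ$-linear stable $\infty$-categories, or equivalently pretriangulated dg categories. We order $\HH$ by $h\le T_ch$ for $c\ge0$. This makes $\HH$ and $H$ into monoidal categories. An \emph{$H$-category} is a category with an action of the monoidal category $H$, and similarly for $\HH$.

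A \emph{sheaf} is an object of the bounded derived category of sheaves of abelian groups. We write $\SSup(F)$ for the singular support and $\ssup(F)$ for its image in the cosphere bundle. For $U$ locally closed, $\ZZ_U$ is the constant sheaf extended by zero. Constructible means $\RR$-constructible, with perfect stalks. We use the standard estimates in \cite[\S5.4]{KS}, and in particular the following facts.
\begin{enumerate}
\item[(S1)] \cite[Proposition 5.4.14]{KS} If $\ssup(F)\cap\ssup(G)=\emptyset$ then $\SSup(\sHom(F,G))\subset\SSup(G)-\SSup(F)$. If moreover $F$ is constructible then $\sHom(F,\ZZ)\otimes G\cong\sHom(F,G)$.
\item[(S2)] \cite[\S3.5, Proposition 5.2.3]{KS} Sheaves on $W$ whose singular support is non-negative on $\partial_s$ are the same as sheaves for the topology whose open sets are those stable under decreasing $s$. The ordered group $\HH$ acts on the poset of these open sets. So such sheaves form an $\HH$-category, with natural maps $\tau_c:F\to T_cF$ for $c\ge0$. They satisfy
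\begin{equation}\label{eq:vertical}
R\Gamma(\{x\}\times[s',s],F)\cong F_{(x,s)}\qquad(s'\le s).
\end{equation}
In particular $R\Gamma(W,F)=0$ if $F$ has compact support.
\item[(S3)] \cite[Theorem 3.7, Remark 3.9, Proposition 3.12]{GKS} Let $(\varphi_r)_{r\in I}$ be a compactly supported family of contactomorphisms of $S^*W$, with $I$ an open cube and $\varphi_0=\id$. The \emph{movie} of a closed set $Z\subset S^*W$ consists of the covectors on $W\times I$ which, for some $w\in Z$, have $W$-component on the ray $\varphi_r(w)$ and annihilate the graph of $r\mapsto(\text{base point of }\varphi_r(w))$. Restriction to $W\times\{r\}$ is an equivalence from the sheaves with $\ssup$ in the movie to the sheaves with $\ssup$ in $\varphi_r(Z)$. A sheaf with compact support corresponds to a sheaf whose support is proper over $I$.
\end{enumerate}

\subsection{Isotopies of sheaves}
Let $I\supset[0,1]$ be an open interval. An \emph{isotopy of sheaves} is a sheaf $\Fscr$ on $W\times I$ such that no non-zero covector in $\SSup(\Fscr)$ has zero $W$-component. Its \emph{trace} is the subset of $S^*W$ formed by these $W$-components for $r\in[0,1]$. Let $\pr:W\times I\to W$ be the projection and put $\int\Fscr=\pr_!(\Fscr_{W\times[0,1]})$. There are restriction maps
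\begin{equation}\label{eq:zigzag}
\textstyle\Fscr_0\leftarrow\int\Fscr\to\Fscr_1.
\end{equation}
For $\Fscr_r=T_{rc}F$, with $F$ as in (S2) and $c\ge0$, the left map is invertible by \eqref{eq:vertical} and the composition is $\tau_c$. The next lemma is a variant of \cite[\S2]{Zh1}.

\begin{lemma}\label{lem:nonchar}
The set $\ssup(\int\Fscr)$ lies in the trace. Let $G$ be a sheaf such that $\ssup(G)$ is disjoint from the trace. If $G$ has compact support, or the support of $\Fscr$ is proper over $I$, then $\RHom(-,G)$ inverts both maps in \eqref{eq:zigzag}.
\end{lemma}
\begin{proof}
The first claim follows from the estimates for tensor products and proper direct images. The fibers of the two maps are $\pr_!(\Fscr_{W\times I'})$ for $I'=(0,1]$ and $I'=[0,1)$. By adjunction
\[
\RHom(\pr_!(\Fscr_{W\times I'}),G)=\RHom(\ZZ_{I'},\Hscr),
\]
where $\Hscr$ is the direct image to $I$ of $\sHom(\Fscr,\pr^!G)$. By (S1), over $[0,1]$ the singular support of the latter sheaf contains no non-zero covector with zero $W$-component. So $\Hscr$ is locally constant near $[0,1]$. As $I'$ is half-open, the right-hand side vanishes.
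\end{proof}

Smooth isotopies do not preserve constructibility, so we use another finiteness condition.

\begin{definition}\label{def:S}
For $Z\subset J$ compact, $\Sscr(Z)$ is the category of compactly supported sheaves $F$ on $W$ such that $\ssup(F)\subset Z$ and such that
\[
\RHom(F,G)^{\oplus S}\to\RHom(F,G^{\oplus S})
\]
is invertible for every set $S$ and every sheaf $G$ with $\ssup(G)\cap Z=\emptyset$. For $\Omega\subset J$ open we put $\Sscr(\Omega)=\bigcup_{Z\subset\Omega}\Sscr(Z)$.
\end{definition}

\begin{lemma}\label{lem:S}
\leavevmode
\begin{enumerate}
\item A compactly supported constructible sheaf with $\ssup$ in $Z$ lies in $\Sscr(Z)$.
\item Let $(\varphi_r)_r$ be a contact isotopy of $J$ and put $Z'=\bigcup_{r\in[0,1]}\varphi_r(Z)$. Every $F\in\Sscr(Z)$ extends functorially to an isotopy of sheaves $\Fscr$ with proper support and with trace in $Z'$. We have $\Fscr_r\in\Sscr(\varphi_r(Z))$ and $\int\Fscr\in\Sscr(Z')$.
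\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from (S1), since $R\Gamma_c$ commutes with direct sums. For (2) we cut off the contact Hamiltonian outside a neighbourhood of $Z'$ and apply (S3). The functor $F\mapsto\Fscr_r$ is the restriction of an autoequivalence of the category of all sheaves, which transforms $\ssup$ by a contactomorphism. Hence $\Fscr_r\in\Sscr(\varphi_r(Z))$. The last claim follows from Lemma \ref{lem:nonchar}.
\end{proof}

\subsection{Thin open sets}
We call an open set $\Omega\subset J$ \emph{thin} if $\Omega\cap T_c\Omega=\emptyset$ for all $c\in[\frac14,\frac12]$. We call $F\in\Sscr(J)$ \emph{null} if $\tau_{1/2}:F\to T_{1/2}F$ is zero.

\begin{lemma}\label{lem:null}
Let $\Omega$ be thin. Then $F\in\Sscr(\Omega)$ is null if and only if $\RHom(F,T_{1/2}G)=0$ for all $G\in\Sscr(\Omega)$.
\end{lemma}
\begin{proof}
The ``if'' direction is clear. By Lemma \ref{lem:nonchar}, composition with $\tau_{1/4}(F)$ is an isomorphism
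\[
\RHom(T_{1/4}F,T_{1/2}G)\to\RHom(F,T_{1/2}G).
\]
Assume $F$ is null. Taking $G=F$ shows that $\tau_{1/4}(F)=0$. So for every $G$ the displayed isomorphism is the zero map.
\end{proof}

It follows that the null objects form a thick subcategory. We define the Verdier quotient
\[
\Cscr(\Omega)=\Sscr(\Omega)/(\text{null objects}).
\]
It is an $H$-category if $\Omega$ is $H$-invariant. By Lemmas \ref{lem:nonchar} and \ref{lem:null}, the maps \eqref{eq:zigzag} obtained from Lemma \ref{lem:S}(2) are invertible in $\Cscr(\Omega)$ if $Z'\subset\Omega$. In particular, for $F\in\Sscr(Z)$,
\begin{equation}\label{eq:tau}
\tau_c(F)\text{ is invertible in }\Cscr(\Omega)\quad\text{if }T_{c'}Z\subset\Omega\text{ for all }c'\in[0,c].
\end{equation}

\begin{proposition}\label{prop:shrink}
Let $\Omega'\subset\Omega$ be thin. Assume there is a contact flow on $J$ which in positive time preserves $\Omega$ and $\Omega'$, and moves every compact subset of $\Omega$ into $\Omega'$. Then $\Cscr(\Omega')\to\Cscr(\Omega)$ is an equivalence.
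\end{proposition}
\begin{proof}
Let $Z\subset\Omega$ be compact. Flowing for long enough gives a functor $\Phi:\Sscr(Z)\to\Sscr(\Omega')$, and \eqref{eq:zigzag} gives natural isomorphisms $F\cong\Phi F$ in $\Cscr(\Omega)$. This proves essential surjectivity, and shows that $\Phi$ preserves null objects. If $F\in\Sscr(Z')$ for a compact $Z'\subset Z\cap\Omega'$, then the isomorphism $F\cong\Phi F$ is already defined in $\Cscr(\Omega')$.

A morphism in $\Cscr(\Omega)$ between $F,G\in\Sscr(\Omega')$ is given by a roof $F\leftarrow F'\to G$ in $\Sscr(Z)$, for $Z$ large. Applying $\Phi$ and composing with $F\cong\Phi F$ and $G\cong\Phi G$, we obtain a morphism in $\Cscr(\Omega')$. By naturality it lifts the given one. Hence the functor is full. A full exact functor which kills no non-zero object is faithful.
\end{proof}

\subsection{Linear symplectic maps}
\begin{proposition}\label{prop:quant}
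For $\gamma\in\tilde\Gscr$ there is an autoequivalence $\mathsf Q_\gamma$ of $\Sscr(J)$ which is linear over the automorphism $h\mapsto\gamma h\gamma^{-1}$ of $\HH$ and sends $\Sscr(Z)$ onto $\Sscr(\gamma Z)$. As such functors, $\mathsf Q_{\gamma'}\mathsf Q_\gamma\cong\mathsf Q_{\gamma'\gamma}$, and $\mathsf Q_h$ is the given action of $h$ for $h\in\HH$.
\end{proposition}
\begin{proof}
Let $r\mapsto\gamma_r$ be a smooth map from a cube $I$ to $\Gscr$, which extends to a neighbourhood of the closure of $I$. Let $\Sscr_I$ be the category of the sheaves $\Fscr$ on $W\times I$ such that, for some compact $Z\subset J$, $\ssup(\Fscr)$ lies in the movie of $Z$ under $(\gamma_r)_r$ and $\Fscr_r\in\Sscr(\gamma_rZ)$ for all $r$. Cutting off as in Lemma \ref{lem:S}, we see from (S3) that every restriction functor $\Sscr_I\to\Sscr(J)$ is an equivalence.

Let $h\in\HH$ act on $W\times I$ by $(z,r)\mapsto(\gamma_rh\gamma_r^{-1}z,r)$. This sends the movie of $Z$ to the movie of $hZ$. As in (S2), $\Sscr_I$ becomes an $\HH$-category, and restriction to $r$ is linear over conjugation by $\gamma_r$.

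We define $\mathsf Q_\gamma$ by composing the inverse of the restriction at the start of a path representing $\gamma$ with the restriction at its end. Two-dimensional cubes show that this is independent of the path and compatible with composition. For a path $(h_r)_r$ in $\HH$, the object extending $F$ is $(h_rF)_r$, which proves the last claim.
\end{proof}

\section{Families of divisors in symplectic tori}\label{sec:families}
Put $\nabla_i=\partial_{x_i}-p_i\partial_s$. For a section $f$ put
\[
j_f=\Im\sum_i\overline{\partial_{p_i}f}\cdot\nabla_if.
\]
This is the Poisson bracket of $d\Re f$ and $d\Im f$ on $\ker\alpha$, so its formation commutes with $\Gscr$. We call $f$ \emph{symplectic} if $j_f>0$ on $f^{-1}(0)$. For a holomorphic section, $j_f$ is a positive multiple of the squared norm of its covariant derivative. So the elements of $\Tscr$ are symplectic.

A \emph{box} for $f$ is a set
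\[
\Omega_f(\delta,\eta)=\{\Re f>\delta,\ |\Im f|<\eta\}\subset J,
\]
where $0<\eta\le\delta$ are such that $j_f>0$ on $\{|f|^2\le\delta^2+\eta^2\}$. A symplectic section has boxes because $H\backslash J$ is compact. Boxes are $H$-invariant, and they are thin since $|\arg f|<\pi/4$ on them. The intersection of two boxes for $f$ is again a box for $f$.

\begin{lemma}\label{lem:boxes}
An inclusion of boxes for $f$ induces an equivalence on $\Cscr(-)$.
\end{lemma}
\begin{proof}
It suffices to treat $\Omega_f(\delta',\eta')\subset\Omega_f(\delta,\eta)$ with $\delta'\ge\delta$ and $\eta'\le\eta$. The contact vector field with Hamiltonian $k$ is
\[
\xi_k=k\,\partial_s+\sum_i\bigl((\partial_{p_i}k)\nabla_i-(\nabla_ik)\partial_{p_i}\bigr).
\]
Take $k=-\Im f$. Then $\xi_k$ is $H$-invariant and hence complete. Since $\partial_sf=2\pi if$, we find
\[
\xi_k(\Im f)=-2\pi\Re f\cdot\Im f,\qquad \xi_k(\Re f)=2\pi(\Im f)^2+j_f.
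\]
So the positive flow preserves both boxes. On the larger box $|\Im f|$ decays at least like $e^{-2\pi\delta r}$, so after a fixed time it is less than $\eta'$. On $\{\delta\le\Re f\le\delta',\ |\Im f|\le\eta'\}$ the function $j_f$ has a positive minimum. So after a further fixed time $\Re f>\delta'$. Now apply Proposition \ref{prop:shrink}.
\end{proof}

We may therefore write $\Cscr_f$ for the $H$-category attached to any box for $f$.

\begin{theorem}\label{th:transport}
The assignment $f\mapsto\Cscr_f$ extends to a functor from the fundamental groupoid of the space of symplectic sections, with the $C^1$-topology, to the homotopy category of $H$-categories. For $\gamma\in\tilde\Gscr$, the functor $\mathsf Q_\gamma$ induces equivalences $\Cscr_f\cong\Cscr_{\gamma f}$ which commute with this parallel transport. Here $\gamma f=f\circ\gamma^{-1}$ is a section for the lattice $\gamma H\gamma^{-1}$.
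\end{theorem}
\begin{proof}
If a box for $f$ is contained in a box for $f'$, the inclusion gives a functor $\Cscr_f\to\Cscr_{f'}$. It does not depend on the boxes, since two such inclusions may be intersected.

Every symplectic section has a neighbourhood $U$ for which there is a $\delta>0$ such that, for all $f,f'\in U$, we have $|f-f'|<\delta/8$ and $j_f>0$ on $\{|f|\le5\delta\}$. The sets $B_n(f)=\Omega_f(n\delta,2^{1-n}\delta)$, $1\le n\le4$, are then boxes, and
\[
B_4(f)\subset B_3(f')\subset B_2(f)\subset B_1(f').
\]
By Lemma \ref{lem:boxes} both compositions of two consecutive inclusions induce equivalences. Hence all three inclusions do (``two out of six''). The inclusions $B_3(f)\subset B_2(f')\subset B_1(f'')$ show that the equivalences $\Cscr_f\to\Cscr_{f'}$ compose correctly on $U$. Subdividing paths and homotopies gives the first claim.

The functor $\mathsf Q_\gamma$ commutes with $\tau_{1/2}$, and $\gamma$ sends boxes for $f$ to boxes for $\gamma f$. This gives the second claim.
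\end{proof}

\section{HMS in the tropical limit}\label{sec:tropical}
\subsection{The periodic FLTZ skeleton}\label{sec:ccc}
For a simplex $\sigma$ and $u\in\RR^\sigma$ put
\[
C(\sigma,u)=\{z\in W\mid\ell_a(z)<u_a\text{ for all }a\in\sigma\}.
\]
Let $\Pi$ be the poset of these sets for integral $u$. The ordered group $H$ acts on $\Pi$. For $C=C(\sigma,u)\in\Pi$, let $\Oscr_C$ be the direct image to $\tilde X$ of the equivariant line bundle $\Oscr(\sum u_aD_a)$ on $U_\sigma$. Its sections are spanned by the $\chi^{-z}$ for $z\in\bar C\cap(M\oplus\ZZ)$.

By \cite[Proposition 3.3]{FLTZ}, both $\RHom_\TT(\Oscr_C,\Oscr_{C'})$ and $\RHom(\ZZ_C,\ZZ_{C'})$ are equal to $\ZZ$ if $C\subset C'$, and vanish otherwise. The proof of the second statement does not use that $u$ is integral. Hence, as in \cite[Theorem 3.4]{FLTZ}, there is a fully faithful $H$-linear functor $\kappa:\Oscr_C\mapsto\ZZ_C$ on the category generated by the $\Oscr_C$. It differs from the functor in loc.\ cit.\ by a shift and by $z\mapsto-z$. More generally, a $Y$-periodic function $\theta:N\to\RR$ defines an $H$-linear functor
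\[
\kappa_\theta:\Oscr_{C(\sigma,u)}\mapsto\ZZ_{C(\sigma,u+\theta)}.
\]
The sheaves in its image have $\ssup$ in
\[
\Lambda_\theta=\bigcup_{\sigma\ne\emptyset}\{z\mid\ell_a(z)\in\theta_a+\ZZ\text{ for all }a\in\sigma\}\times\operatorname{conv}(\sigma)\subset J.
\]
Put $\Lambda=\Lambda_0$. Let $\Sscr_\Lambda$ be the category of compactly supported constructible sheaves with $\ssup$ in $\Lambda$. Let $\Pscr$ be the category of $\TT$-equivariant perfect complexes on $\tilde X$ whose support is proper over $\ZZ$. By taking \v Cech resolutions we see that $\Pscr$ lies in the domain of $\kappa$.

\begin{proposition}\label{prop:ccc}
The sheaves in $\kappa_\theta(\Pscr)$ have compact support, and $\kappa:\Pscr\to\Sscr_\Lambda$ is an equivalence. For $F,G\in\Sscr_\Lambda$ and $0\le c<1$, $\tau_c$ induces
\begin{equation}\label{eq:gap}
\RHom(F,G)\cong\RHom(F,T_cG).
\end{equation}
In particular no non-zero object of $\Sscr_\Lambda$ is null.
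\end{proposition}
\begin{proof}
Checking on the $\Oscr_C$, we find that the stalk of $\kappa_\theta(E)$ at $z$ is
\[
R\Gamma\Bigl(\tilde X,E\bigl(-\textstyle\sum_a(\lfloor\ell_a(z)-\theta_a\rfloor+1)D_a\bigr)\Bigr)^\TT.
\]
Let $E\in\Pscr$. Up to characters, only finitely many of these line bundles occur near the support of $E$, and for each of them the total cohomology is finitely generated. So the stalk vanishes for $z$ outside a bounded set.

Let $F\in\Sscr_\Lambda$. The covectors in $\SSup(F)$ lie in a finite subfan $\Sigma_0$. Choose a finite subfan $\Sigma_1$ containing all cones which meet $|\Sigma_0|-\{0\}$, and extend it to a smooth complete fan, with toric scheme $X'$. The Main Theorem of \cite{FLTZ} states that $\kappa$ is an equivalence from $\Perf_\TT(X')$ to the compactly supported constructible sheaves with singular support in the skeleton of that fan, and that it turns tensor product into convolution. So $F=\kappa(E)$ with $E\in\Perf_\TT(X')$.

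Let $x_\sigma$ be the fixed section of a maximal cone $\sigma\notin\Sigma_1$. The covectors in $\SSup(\kappa(\Oscr_{x_\sigma}))$ lie in $\sigma$, which meets $|\Sigma_0|$ only in $0$. So the convolution of $F$ and $\kappa(\Oscr_{x_\sigma})$ is locally constant with compact support, and hence it is zero. Thus the support of $E$ misses $x_\sigma$. Being closed and invariant, it lies in the open subscheme defined by $\Sigma_1$. Hence $E\in\Pscr$.

It suffices to check \eqref{eq:gap} for $\ZZ_C$ and $\ZZ_{C'}$ with $C,C'\in\Pi$. There it holds because $C\subset T_cC'$ if and only if $C\subset C'$.
\end{proof}

\subsection{Theta functions near a cusp}\label{sec:cusp}
Let $\lambda>0$ and view $Q$ also as a map $N_\RR\to M_\RR$. A \emph{potential} is a smooth function $\psi$ on $M_\RR$ with positive definite Hessian $\psi''$, such that $\psi(\rho)-\frac1{2\lambda}Q^{-1}(\rho)$ is periodic for $\lambda QY$. For a potential, $p=d\psi(\rho)$ defines a diffeomorphism $M_\RR\to N_\RR$. For $\theta$ as above we put
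\begin{gather*}
w_a(p)=e^{-\lambda\nu(a)+\langle\rho,a\rangle-\psi(\rho)},\qquad e_a(z)=e^{2\pi i(\ell_a(z)-\theta_a)},\\
f_{\psi,\theta}=\sum_{a\in N}w_ae_a,\qquad v=\sum_{a\in N}(a-p)w_ae_a.
\end{gather*}
Completing the square shows that $w_{a+y}(p+y)=w_a(p)$ for $y\in Y$. So $f=f_{\psi,\theta}$ is a section. Differentiating gives
\begin{equation}\label{eq:j}
\nabla f=2\pi iv,\qquad\partial_pf=(\psi'')^{-1}v,\qquad j_f=2\pi\,\bar v^{\,t}(\psi'')^{-1}v.
\end{equation}
Up to a nowhere vanishing factor, $f$ is the theta function
\[
\vartheta_\theta(\rho+2\pi ix)=\sum_{a\in N}e^{-\lambda\nu(a)-2\pi i\theta_a}e^{\langle\rho+2\pi ix,a\rangle},
\]
and on its zero set $v$ is the same multiple of $d\vartheta_\theta$. So $f_{\psi,\theta}$ is symplectic if and only if $\vartheta_\theta$ has a smooth divisor, whatever $\psi$ is.

We use two potentials. For $\psi_0=\frac1{2\lambda}Q^{-1}$, the first two equations in \eqref{eq:j} say that $f_{\psi_0,\theta}$ is holomorphic for the linear coordinates $\lambda Qp+2\pi ix$. The second potential is $\psi_1=\log\vartheta_0(\rho)$, for which
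\begin{equation}\label{eq:prob}
\sum_aw_a(p)=1,\qquad\sum_aw_a(p)\,a=p,
\end{equation}
and $\psi_1''$ is the covariance matrix of $(w_a)_a$. We write $f_\theta=f_{\psi_1,\theta}$. Let $\bar w_a(p)$ be the barycentric coordinates of $p$ for $\Sigma$, and put $\bar f_\theta=\sum_a\bar w_ae_a$.

\begin{lemma}\label{lem:limit}
As $\lambda\to\infty$ we have $f_\theta\to\bar f_\theta$ uniformly. For every $d<1$ and $\lambda\gg0$ we have $j_{f_\theta}>0$ on $\{|f_\theta|\le d\}$. Both statements are uniform in $\theta$.
\end{lemma}
\begin{proof}
By periodicity we may assume that $p$ lies in a fixed maximal simplex $\sigma$. Let $\nu_\sigma$ be $\nu$ minus the affine function agreeing with it on $\sigma$. Then $\nu_\sigma(a)\ge c_0(1+|a|)$ for $a\notin\sigma$, with $c_0>0$. Put $E=\sum_aw_a\nu_\sigma(a)$.

We have $\log w_a=-\lambda\nu_\sigma(a)+L(a)$ with $L$ affine. Since $w_a\le1$, $L$ is non-positive on the vertices of $\sigma$, and hence $L(p)\le0$. By \eqref{eq:prob} and Jensen's inequality,
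\[
\lambda E\le\lambda E-L(p)=-\sum_aw_a\log w_a\le E+\log\sum_ae^{-\nu_\sigma(a)}.
\]
So $\sum_{a\notin\sigma}(1+|a|)w_a=O(1/\lambda)$. Then \eqref{eq:prob} gives $w_a-\bar w_a=O(1/\lambda)$ for $a\in\sigma$. Hence $f_\theta\to\bar f_\theta$ and $v\to\bar v:=\sum_{a\in\sigma}(a-p)\bar w_ae_a$, uniformly.

If $\bar v=0$ then
\[
\sum_{a\in\sigma}\bar w_ae_a\,(a,1)=\bar f_\theta\cdot(p,1)=\sum_{a\in\sigma}\bar w_a\bar f_\theta\,(a,1).
\]
The vectors $(a,1)$ are linearly independent. So $e_a=\bar f_\theta$ whenever $\bar w_a\ne0$, and therefore $|\bar f_\theta|=1$. Now $\bar v$ and $\bar f_\theta$ are continuous functions of $(p,(e_a)_{a\in\sigma})$, which ranges over a compact set. So $|\bar v|$ has a positive lower bound on $\{|\bar f_\theta|\le(1+d)/2\}$. We conclude by \eqref{eq:j}.
\end{proof}

We now fix $\epsilon=1/100$, $\delta=\cos(\pi\epsilon)$ and $\eta=\frac12\sin(\pi\epsilon)$, and we put
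\[
\Omega'_\theta=\Omega_{f_\theta}(\delta,\eta),\qquad\Omega_\theta=\Omega_{f_\theta}(\tfrac12,\tfrac12).
\]
By Lemma \ref{lem:limit} we may fix $\lambda$ so large that these sets are boxes for all $\theta$, and that the following properties hold.
\begin{enumerate}
\item[(T1)] $\Lambda_\theta\subset\Omega'_\theta$. Indeed $\bar f_\theta=1$ on $\Lambda_\theta$.
\item[(T2)] If $(z,p)\in\Omega'_0$, there is an $a$ with $\bar w_a(p)>0$ and $\operatorname{dist}(\ell_a(z),\ZZ)<\epsilon$. Indeed $\Re\bar f_0>\cos(2\pi\epsilon)$ on $\Omega'_0$.
\item[(T3)] $T_c\Omega'_\theta\subset\Omega_\theta$ for $|c|\le2\epsilon$. This follows from $|f_\theta|\le1$.
\end{enumerate}
In particular $\vartheta_\theta$ has a smooth divisor, so $b_\theta:=f_{\psi_0,\theta}\in\Tscr$. The potentials form a convex set, and the segment $[\psi_0,\psi_1]$ gives a path of symplectic sections from $b_\theta$ to $f_\theta$.

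\subsection{Rounding}
\begin{theorem}\label{th:hms}
The functor $\kappa$ induces an equivalence of $H$-categories $\Pscr\cong\Cscr_{f_0}$. Hence by parallel transport $\Pscr\cong\Cscr_{b_0}$.
\end{theorem}
\begin{proof}
Write $\Omega'=\Omega'_0$ and $\Omega=\Omega_0$. By (T1) and Lemma \ref{lem:S}(1), $\Sscr_\Lambda\subset\Sscr(\Omega')$. By Proposition \ref{prop:ccc} we have to show that $\Sscr_\Lambda\to\Cscr(\Omega')$ is an equivalence. We construct an inverse in several steps. Let $F\in\Sscr(Z)$ with $Z\subset\Omega'$ compact.

\medskip\noindent(1) \emph{Cohomology on cones.} For $u\in\RR^\sigma$ put
\[
O(\sigma,u)=\{z\mid\ell_a(z)>u_a\text{ for all }a\in\sigma\},\qquad F(\sigma,u)=R\Gamma_c(O(\sigma,u),F).
\]
For $u\ge u'$ there is a natural map $F(\sigma,u)\to F(\sigma,u')$. Call $u$ \emph{good} if all $u_a$ lie in $[\epsilon,1-\epsilon]+\ZZ$.

Let $G_u$ be the constant sheaf on the closure of $O(\sigma,u)$. If $(z,p)\in\ssup(G_u)$, then $p\in\operatorname{conv}(\sigma)$ and $\ell_a(z)=u_a$ whenever $\bar w_a(p)>0$. So for good $u$, (T2) shows that $\ssup(G_u)\cap Z=\emptyset$. Then $F(\sigma,u)=\RHom(G_u,F)$ by (S1). We apply Lemma \ref{lem:nonchar} to the $G_u$ along a segment. It shows that $F(\sigma,u)\to F(\sigma,u')$ is invertible if $u\ge u'$ lie in the same connected component of the good set.

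Let $u$ be good and put $P=F(\sigma,u)$. By Verdier duality
\[
\RHom(P,\ZZ^{\oplus S})=\RHom(F,G_u^{\oplus S})[g+1].
\]
By Definition \ref{def:S}, the map $\RHom(P,\ZZ)\otimes P'\to\RHom(P,P')$ is therefore invertible for free $P'$, and hence for every bounded complex $P'$. Taking $P'=P$ shows that $P$ is perfect.

Assume $\sigma\neq\emptyset$ and $\operatorname{conv}(\sigma)$ misses the projection of $Z$ to $N_\RR$. Then $\ssup(G_u)\cap Z=\emptyset$ for all $u$. So $F(\sigma,u)$ does not depend on $u$, and it vanishes because it does so for $u\gg0$. It also vanishes for $\sigma=\emptyset$, by (S2). Thus $F(\sigma,-)=0$ for all but finitely many $\sigma$.

\medskip\noindent(2) \emph{The operators $\mathsf P_\phi$.} Let $\phi:\RR\to\RR$ be non-decreasing and right continuous, with $\phi-\id$ bounded. The sets
\[
O_{\sigma,\phi}=\{(z,z')\in W\times W\mid\ell_a(z')>\phi(\ell_a(z))\text{ for all }a\in\sigma\}
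\]
are open. With the simplicial boundary maps they form a complex
\[
\Mscr_\phi=\Bigl(\bigoplus_{|\sigma|=g+1}\ZZ_{O_{\sigma,\phi}}\to\cdots\to\bigoplus_{|\sigma|=1}\ZZ_{O_{\sigma,\phi}}\to\ZZ_{W\times W}\Bigr)
\]
ending in degree zero. Put $\mathsf P_\phi F=\pr_{1!}(\Mscr_\phi\otimes\pr_2^{-1}F)$. For $\phi\ge\phi'$ there is a natural map $\mathsf P_\phi F\to\mathsf P_{\phi'}F$. The sets $O_{\sigma,\phi}$ are stable under decreasing $s$. So $\mathsf P_\phi F$ is as in (S2), and $\tau_c(\mathsf P_\phi F)$ is the map belonging to $\phi\ge\phi(\cdot-c)$.

By (1), $\mathsf P_\phi F$ is a finite extension of shifts of sheaves $\mathsf P_{\sigma,\phi}F$ with stalks
\begin{equation}\label{eq:stalk}
(\mathsf P_{\sigma,\phi}F)_z=F\bigl(\sigma,(\phi(\ell_a(z)))_{a\in\sigma}\bigr).
\end{equation}

Let $k$ be the piecewise linear extension to $N_\RR$ of $a\mapsto\ell_a(z')-\phi(\ell_a(z))$. The stalk of $\Mscr_\phi$ at $(z,z')$ computes the reduced homology of the full subcomplex of $\Sigma$ on the vertices where $k>0$. This subcomplex is a deformation retract of $\{k>0\}$. We draw two conclusions.

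First let $\phi=\id-c$. Then $k$ is affine, so $\{k>0\}$ is contractible unless it is empty. It is empty exactly when $x'=x$ and $s'\le s-c$. By \eqref{eq:vertical} we get $\mathsf P_{\id-c}F=T_cF$, and the natural maps between these sheaves are the maps $\tau$.

Secondly, $\mathsf P_\phi F$ has compact support. Indeed $k$ differs from $p\mapsto\ell_p(z'-z)$ by a function whose Lipschitz constant is bounded independently of $z,z'$. If $|x'-x|$ is large, then $k$ increases at a definite rate in a fixed direction, and $\{k>0\}$ is contractible. So $x$ is bounded on the support. For bounded $x$ and $|s|\gg0$, each of the finitely many relevant cones in \eqref{eq:stalk} either misses the support of $F$ or contains it. In both cases the stalk is zero.

\medskip\noindent(3) \emph{Rounding lands in $\Sscr_\Lambda$.} Put $\phi_0(y)=\lfloor y\rfloor+\frac12$. By base change $\mathsf P_{\sigma,\phi_0}F$ is constant on each set
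\[
\{z\mid n_a\le\ell_a(z)<n_a+1\text{ for all }a\in\sigma\}\qquad(n\in\ZZ^\sigma),
\]
and by (1) its stalks are perfect. The constant sheaves on these sets have $\ssup$ in $\Lambda$. Hence $\mathsf P_{\phi_0}F\in\Sscr_\Lambda$.

Let $\phi_1(y)$ be the point of $[\lfloor y\rfloor+\epsilon,\lfloor y\rfloor+1-\epsilon]$ nearest to $y$. By (1) and \eqref{eq:stalk} the maps
\[
\mathsf P_{\phi_0}F\leftarrow\mathsf P_{\max(\phi_0,\phi_1)}F\to\mathsf P_{\phi_1}F
\]
are invertible. So $\mathsf P:=\mathsf P_{\phi_1}$ is a functor $\Sscr(\Omega')\to\Sscr_\Lambda$.

\medskip\noindent(4) \emph{Rounding does not change the object.} The inequalities
\[
y+\epsilon\ge\phi_1(y)\ge y-\epsilon\ge\phi_1(y-2\epsilon)
\]
give natural maps
\[
T_{-\epsilon}F\to\mathsf PF\to T_\epsilon F\to T_{2\epsilon}\mathsf PF.
\]
Both compositions of two consecutive maps are $\tau_{2\epsilon}$. They are invertible in $\Cscr(\Omega)$ by (T3) and \eqref{eq:tau}. By two out of six, all three maps are invertible there. So we have natural isomorphisms $\mathsf PF\cong T_\epsilon F\cong F$ in $\Cscr(\Omega)$.

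\medskip\noindent(5) \emph{Conclusion.} If $F$ is null, then $\mathsf PF$ is null by (4), and hence zero by Proposition \ref{prop:ccc}. So we obtain functors
\[
\Sscr_\Lambda\to\Cscr(\Omega')\xrightarrow{\ \mathsf P\ }\Sscr_\Lambda\to\Cscr(\Omega).
\]
The composition of the last two is an equivalence by (4) and Lemma \ref{lem:boxes}. For $F\in\Sscr_\Lambda$, \eqref{eq:gap} lifts $\mathsf PF\to T_\epsilon F$ uniquely to a natural map $\mathsf PF\to F$. Its cone is null by (4), and hence zero. So the composition of the first two functors is an equivalence as well. Therefore all three are equivalences.
\end{proof}

\section{Descent to the Mumford model}\label{sec:descent}
Fix a period pairing $q$. For $h\in H$, let $R_h$ be the free $R$-module of rank one spanned by the operators in $\hat H$ lying over $h$. Then $R_hR_{h'}=R_{hh'}$ and $R_h\subset R_{T_1h}=\varpi^{-1}R_h$. So $h\mapsto R_h$ is a monoidal functor $H\to\Perf(R)$. For an $H$-category $\Cscr$ we form the idempotent complete tensor product
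\[
\Cscr_q=\Perf(R)\otimes_H\Cscr.
\]
It is generated by the objects of $\Cscr$. As the objects of $H$ are invertible,
\begin{equation}\label{eq:orbit}
\RHom_{\Cscr_q}(E,F)=\Bigl(\bigoplus_{h\in H}\RHom_\Cscr(E,hF)\Bigr)\otimes^L_{\ZZ[t]}R,
\end{equation}
where $t$ acts by $\tau_1$ on the left and by $\varpi$ on the right. This complex is $\Gamma$-graded, and $q$ only enters in the composition.

Let $\mathsf D_q(\Cscr)\subset\operatorname{Ind}(\Cscr_q)$ consist of the objects $F$ such that $\RHom(E,F)\in\Perf(R)$ for all $E\in\Cscr_q$. This construction is functorial for pairs $(\iota,\Phi)$, where $\iota:\hat H\to\hat H'$ is an isomorphism fixing $K^*$ and $\Phi:\Cscr\to\Cscr'$ is an equivalence which is linear over the induced map $H\to H'$. For $\hat h\in\hat H$ over $h$, the pair $(\operatorname{Ad}\hat h,h)$ induces a functor isomorphic to the identity. A character $\xi\in\Hom(\Gamma,R^*)$ defines an automorphism of $\hat H$ which is trivial on $H$, and the pair $(\xi,\id)$ acts by rescaling the graded pieces of \eqref{eq:orbit}.

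\begin{proposition}\label{prop:descent}
For a Mumford model $X$ we have $\mathsf D_q(\Pscr)\cong D^b(\coh(X))$. Up to sign conventions, $\xi\in\Hom(\Gamma,R^*)$ acts as translation by $\xi|_M\in N\otimes R^*$, followed by tensoring with the line bundle defined by the character $\xi|_Y$.
\end{proposition}
\begin{proof}
Let $\mathsf c$ be the $Y$-covering of the completion of $X$. For $E\in\Pscr$ let $E_R$ be its derived pullback to $\tilde X_R$. The sections of $(\Oscr_C)_R$ form a submodule of $K[M]$. An operator $\hat h\in\hat H$ maps it onto the module of sections of $(\Oscr_{hC})_R$, compatibly with a deck transformation. These maps are natural in $C$ and multiplicative in $\hat h$. So $E\mapsto\mathsf c_*E_R$ factors through a functor
\[
\Pscr_q\to D^b_{\partial X}(\coh(X)).
\]
We have $\RHom_X(\mathsf c_*E_R,\mathsf c_*F_R)=\bigoplus_{y\in Y}\RHom_{\tilde X_R}(E_R,yF_R)$. By base change and the decomposition into $\TT$-weights, this is \eqref{eq:orbit}. So the functor is fully faithful. Its image contains the direct images of all line bundles on the closed toric strata of the special fiber. These strata are smooth toric varieties, so line bundles generate their derived categories. By induction on the support, the functor is an equivalence.

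As $X$ is regular, it follows that $\operatorname{Ind}(\Pscr_q)$ is the category of $\varpi$-torsion quasi-coherent complexes on $X$. Completion identifies this with the category of derived $\varpi$-complete complexes \cite{DG}. Let $F$ be complete. Then $F\in\mathsf D_q(\Pscr)$ if and only if $\RHom(G,F)\otimes^L_RR/\varpi$ is perfect for all $G\in\Perf(X)$. By Nakayama's lemma for complete complexes, this holds if and only if all $\RHom(G,F)$ are perfect over $R$. Embedding $X$ in a projective space and using Beilinson's resolution, we see that this means $F\in D^b(\coh(X))$. Conversely, coherent complexes on $X$ are complete.

Finally, the stated translation and line bundle fix the objects $\mathsf c_*E_R$, since $E$ is equivariant and the line bundle is trivial on the cover. They rescale the morphisms according to their $M$-degree and their $Y$-degree respectively.
\end{proof}

\section{HMS action of the fundamental group of the SKMS}
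We take as base point the theta function $b=b_0$ of \S\ref{sec:cusp}.

\begin{theorem}\label{th:main}
Let $X$ be a Mumford model with monomial periods. Then $\pi_1(\Kscr,b)$ acts on $D^b(\coh(X))$, as an object of the homotopy category of $R$-linear dg categories. It also acts on $\Perf(\partial X)$ and on $D^b(\coh(\partial X))$.
\end{theorem}
\begin{proof}
By Theorem \ref{th:hms} and Proposition \ref{prop:descent}, $D^b(\coh(X))\cong\mathsf D_q(\Cscr_b)$. We use the description of $\pi_1(\Kscr,b)$ in Lemma \ref{lem:pi1}.
\begin{enumerate}
\item Consider $\gamma\in\tilde\Nscr$ and a path from $\gamma b$ to $b$ in $\Tscr$. By Theorem \ref{th:transport} we get an equivalence
\[
\Cscr_b\xrightarrow{\mathsf Q_\gamma}\Cscr_{\gamma b}\to\Cscr_b,
\]
which is linear over conjugation by $\gamma$. We extend this automorphism of $H$ to $\hat H=H\times R^*$ by the identity of $R^*$. This gives an autoequivalence of $\mathsf D_q(\Cscr_b)$.
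\item By Theorem \ref{th:transport} and Proposition \ref{prop:quant}, it only depends on $\gamma$ and the homotopy class of the path, and it is compatible with composition.
\item The identity component of $\tilde\Nscr$ is $\{T_c\mid c\in\RR\}$. For small $c\ge0$, \eqref{eq:tau} shows that $\tau_c$ is an $H$-linear isomorphism between parallel transport along $(T_{rc}f)_{r\in[0,1]}$ and $\mathsf Q_{T_c}:\Cscr_f\to\Cscr_{T_cf}$. So the autoequivalence is also invariant under homotopies which move $\gamma$.
\item An element $h\in H$, with the constant path, gives the pair $(\operatorname{Ad}h,h)$. This acts trivially by \S\ref{sec:descent}.
\end{enumerate}
Hence we obtain an action of $\pi_1(\Kscr,b)$. It induces an action on $\Perf(\partial X)=\Perf(X)\otimes_RR/\varpi$. It therefore acts on $D^b(\coh(\partial X))$, which consists of the objects of $\operatorname{Ind}(\Perf(\partial X))$ having finite dimensional $\RHom$ from every perfect complex.
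\end{proof}

Let $n:N\to\ZZ$ be $Y$-periodic. Then $\sum_an_aD_a$ descends to a divisor $D_n$ on $X$, and every divisor supported on $\partial X$ is of this form. Moreover $(b_{rn})_{r\in[0,1]}$ is a loop in $\Tscr$.

\begin{proposition}\label{prop:line}
The loop $(b_{rn})_r$ acts by $-\otimes\Oscr_X(D_n)$.
\end{proposition}
\begin{proof}
Interpolating the potentials, we may replace the loop by $(f_{rn})_r$. By (T1) we have functors $\kappa_{rn}:\Pscr\to\Cscr_{f_{rn}}$.

Let $\theta\le\theta'\le\theta+c$, with $c$ small and $\theta$ close to $rn$. In
\[
\kappa_\theta\to\kappa_{\theta'}\to\kappa_{\theta+c}\to\kappa_{\theta'+c}
\]
both compositions of two consecutive maps are $\tau_c$. So all three maps are invertible in $\Cscr(\Omega_{rn})$, by \eqref{eq:tau}. For $r'$ close to $r$ we get $H$-linear isomorphisms
\[
\kappa_{r'n}\cong\kappa_{\max(rn,r'n)}\cong\kappa_{rn}
\]
in $\Cscr(\Omega_{rn})$. Hence parallel transport around the loop carries $\kappa_0$ to $\kappa_n=\kappa_0\circ(-\otimes\Oscr(\sum_an_aD_a))$.
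\end{proof}

\section{The induced action on the generic fiber}
Let $X$ be a Mumford model with arbitrary periods and generic fiber $A$. Then $A=\Hom(M,\Gm)/Y$ and $\hat A=\Hom(Y,\Gm)/M$ \cite[Ch.~II, III]{FC}. Hence
\begin{equation}\label{eq:unif}
A\times\hat A=\Hom(\Gamma,\Gm)/\Gamma,
\end{equation}
where $\Gamma$ is embedded using $e$. A point of $A\times\hat A$ acts on $D^b(\coh(A))$ by translation and tensor product. We choose the signs in \eqref{eq:unif} so that on $\Hom(\Gamma,R^*)$ this is the action in Proposition \ref{prop:descent}.

We recall the following results of Orlov \cite[\S\S2,3]{Or}. An equivalence $\Phi:D^b(\coh(A))\to D^b(\coh(A'))$ intertwines these actions through an isomorphism $o(\Phi):A\times\hat A\to A'\times\hat A'$. This isomorphism is \emph{isometric}, which means that
\[
o(\Phi)=\begin{pmatrix}a&b\\c&d\end{pmatrix}\quad\text{has inverse}\quad\begin{pmatrix}\hat d&-\hat b\\-\hat c&\hat a\end{pmatrix}.
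\]
Moreover $o(\Phi)$ determines $\Phi$ up to a shift and the action of $(A\times\hat A)(K)$.

\begin{lemma}\label{lem:isometric}
\leavevmode
\begin{enumerate}
\item The isometric isomorphisms $A\times\hat A\to A'\times\hat A'$ are those induced by the isomorphisms $\Gamma\to\Gamma'$ carrying $e$ to $e'$.
\item Let $\Phi:D^b(\coh(X))\to D^b(\coh(X'))$ be induced by a pair $(\iota,\Pscr\cong\Pscr')$ as in \S\ref{sec:descent}, and let $\Phi_K$ be the equivalence obtained by inverting $\varpi$. Then $o(\Phi_K)$ is induced by $\iota:\Gamma\to\Gamma'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A homomorphism $o$ is the same as a map $o_*:\Gamma\to\Gamma'$ on periods together with a map $o^*:\Gamma'\to\Gamma$ on characters, such that $e'(o_*\mu,\mu')=e(\mu,o^*\mu')$. Duality exchanges periods and characters. Since $e$ has opposite signs on $Y\times M$ and $M\times Y$, the map $o_*$ is the map on characters of the second matrix above. So $o$ is isometric if and only if $o_*=(o^*)^{-1}$, and this proves the claim.

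(2) By construction $\Phi$ intertwines the actions of $\xi\in\Hom(\Gamma,R^*)$ and of $\xi\circ\iota^{-1}$. So the two isomorphisms agree on the image of $\Hom(\Gamma,R^*)$. This image is $\varpi$-adically open in $(A\times\hat A)(K)$, and hence Zariski dense.
\end{proof}

\begin{theorem}\label{th:generic}
In Theorem \ref{th:main}, the induced action of $\pi_1(\Kscr,b)$ on $A\times\hat A$ is given by the monodromy on $\Gamma=H_1(B,\ZZ)$. Its image is the group $\Sp(\Gamma)$ of all isometric automorphisms.
\end{theorem}
\begin{proof}
The first claim follows from Lemmas \ref{lem:pi1} and \ref{lem:isometric}(2). For monomial periods, preserving $e$ is the same as preserving the symplectic form on $\Gamma$. The map $\tilde\Nscr\to\Sp(\Gamma)$ is onto by Lemma \ref{lem:lift}, and $\Tscr$ is connected. This gives the second claim.
\end{proof}

\begin{theorem}\label{th:extend}
Let $X$, $X'$ be Mumford models with arbitrary periods, and let $\Psi:D^b(\coh(A))\to D^b(\coh(A'))$ be a $K$-linear exact equivalence. Then the composition of $\Psi$ with a suitable translation extends to an $R$-linear equivalence $D^b(\coh(X))\cong D^b(\coh(X'))$.
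\end{theorem}
\begin{proof}
As $\dim A=\dim A'$, we may identify $N$ with $N'$. By Lemmas \ref{lem:isometric}(1) and \ref{lem:lift}, $o(\Psi)$ comes from an isomorphism $\iota:\hat H\to\hat H'$, which induces on $H$ the conjugation by some $\gamma\in\tilde\Gscr$. Let $b\in\Tscr$ and $b'\in\Tscr'$ be the base points belonging to $X$ and $X'$. Choose a path from $\gamma b$ to $b'$ in the connected space $\Tscr'$. By Theorems \ref{th:transport} and \ref{th:hms} we obtain an equivalence
\[
\Pscr\cong\Cscr_b\xrightarrow{\mathsf Q_\gamma}\Cscr_{\gamma b}\cong\Cscr_{b'}\cong\Pscr',
\]
which is linear over $\iota$. By Proposition \ref{prop:descent} it induces $\Phi:D^b(\coh(X))\cong D^b(\coh(X'))$, and by Lemma \ref{lem:isometric}(2) we have $o(\Phi_K)=o(\Psi)$. So $\Psi$ and $\Phi_K$ differ by a translation, a shift and a line bundle. The line bundle extends because $X$ is regular.
\end{proof}

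\end{document}
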